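\documentclass[11pt,twoside,reqno]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[all]{xy}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\Fitt}{\operatorname{Fitt}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\SU}{\operatorname{SU}}
\newcommand{\UU}{\operatorname{U}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\IGr}{\mathrm{IGr}}
\newcommand{\Fl}{\mathrm{Fl}}
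\newcommand{\loc}{\mathrm{loc}}
\newcommand{\naive}{\mathrm{naive}}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\MM}{\mathbb M}
\newcommand{\bF}{\mathbf F}
\newcommand{\ba}{\mathbf a}
\newcommand{\br}{\mathbf r}
\newcommand{\bs}{\mathbf s}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\ext}{{\textstyle\bigwedge}}
\newcommand{\wt}{\widetilde}
\newcommand{\lr}{\longrightarrow}

\title[Unitary wedge models over CM fields]{Twisted Schubert varieties and the flatness of unitary wedge models over arbitrary CM fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a single wedge condition on the Lie algebra makes the moduli space of principally polarized abelian schemes with an action of $O_F$ flat, normal and Cohen--Macaulay, for every CM field $F$, every signature and every odd prime. No restriction is placed on the ramification of $F$. The case of a quadratic extension is Pappas's conjecture. The main step is to prove that the Schubert varieties of a ramified unitary group at the self-dual vertex are defined, as schemes, by minors, for all coweights. We do this by lowering the order of a pole one step at a time, using a two-sided Kempf collapsing on which the leading coefficient has a reduced divisor.
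\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}
Rapoport and Zink \cite{RZ96} defined integral models of PEL Shimura varieties by extending the moduli problem to mixed characteristic, and reduced the study of their singularities to local models. Pappas \cite{Pap00} found that these models need not be flat when the group is unitary and the prime is ramified. For a self-dual lattice he proposed a correction, the wedge condition, conjectured that it restores flatness, and proved this in signature $(n-1,1)$. Flat models can now be constructed for all groups by taking closures \cite{PZ13,Lev16,AGLR}. A closure, however, comes with no description of its points over a non-reduced ring, and such a description is what one uses in deformation theory and in arithmetic intersection theory.

The most recent progress on Pappas's conjecture is due to Luo \cite{Luo26}, who proved it in signature $(r,s)$ when $r>s$ and $p\geq 2s-1$. This concerns one quadratic extension and one signature. A unitary Shimura variety over a CM field $F$ has one signature for each archimedean place. When $p$ ramifies in the totally real subfield, these signatures interact in the special fiber, and the singularities are no longer those of square-zero matrices. At primes that are unramified in the CM extension, this situation was studied in \cite{PR03,MWY21}. For signature $(n-1,1)$ at one place and definite signature at the others, it is treated by means of Eisenstein conditions, see \cite{RSZ21,LMZ25}. For general groups, Louren\c co, Richarz, Viehmann and Wedhorn \cite{LRVW26} give moduli problems that are topologically flat, and leave their scheme structure open.

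The underlying algebraic question is whether a Schubert variety in an affine Grassmannian is defined, as a scheme, by the obvious bounds on poles. For split groups this description was proposed by Finkelberg and Mirkovi\'c \cite{FM99}, see also \cite{KMW18}. It is correct for $\SL_n$ in characteristic zero \cite{KMWY18}. Besson, Hong and Yu \cite{BHY26} have shown that it fails in every type other than $A$ and $C$. In this paper we answer the question for ramified unitary groups at the self-dual vertex, and deduce a flat moduli description for all CM fields and all signatures.

\subsection{Main result}
Let $F$ be a CM field and let $n\geq 1$. A \emph{signature} is a family $\br=(r_\tau)$ of integers $r_\tau\geq 0$, indexed by the embeddings $\tau:F\to\overline{\QQ}$, with $r_\tau+r_{\bar\tau}=n$. Let $E$ be its reflex field and put $g=\sum_\tau r_\tau$. Choose a $\ZZ$-basis $(a_l)$ of $O_F$ and let $\ba=\sum_l t_la_l$ be the generic element, where the $t_l$ are variables.

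Let $\cA_\br$ be the stack over $O_E[1/2]$ of principally polarized abelian schemes $A$ of dimension $g$ with an action of $O_F$, on which the Rosati involution is complex conjugation, such that
\begin{equation}\label{equ:intro-wedge}
\ext^{g-i}\bigl(\ba\mid\Lie A\bigr)\equiv 0 \mod \prod_\tau \tau(\ba)^{\max(r_\tau-i,\,0)}
\qquad\text{for }0\leq i<n.
\end{equation}
Thus every $(g-i)\times(g-i)$ minor is required to be divisible by the indicated polynomial in the $t_l$. The case $i=0$ is the Kottwitz condition.

\begin{theorem}[Theorem \ref{thm:global}]
For every CM field $F$ and every signature $\br$, the stack $\cA_\br$ is flat over $O_E[1/2]$, normal and Cohen--Macaulay. Its fibers are geometrically reduced.
\end{theorem}

The prime may be wildly ramified in $F$, and may be small compared with $n$. The proof also determines when the two older moduli problems are flat.

\begin{theorem}[Corollaries \ref{cor:Pappas} and \ref{cor:Kottwitz}]
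Let $p$ be an odd prime.
\begin{enumerate}
\item Pappas's wedge local model is flat for every ramified quadratic extension of $p$-adic fields and every signature $(r,s)$.
\item The Kottwitz condition alone defines a flat local model if and only if $|r_\tau-r_{\tau'}|\leq 1$ whenever $\tau$ and $\tau'$ induce the same homomorphism $O_F\to\overline{\mathbb F}_p$.
\end{enumerate}
\end{theorem}

Both theorems rest on the following one. Let $k$ be an algebraically closed field of characteristic $p>2$, and let $k(\!(u)\!)$ carry the involution $u\mapsto -u$. Fix a self-dual lattice $L_0$ in a hermitian space of dimension $n$ over $k(\!(u)\!)$, and put $m=\lfloor n/2\rfloor$. Let $\Gr$ be the ind-scheme of self-dual lattices $L$ with $\ext^nL=\ext^nL_0$. The orbits of the unitary group of $L_0$ on $\Gr$ are indexed by partitions $\lambda=(\lambda_1\geq\cdots\geq\lambda_m\geq 0)$. Let $Y_\lambda$ be the reduced orbit closure.

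\begin{theorem}[Theorem \ref{thm:equations}]\label{thm:intro-equations}
For every $\lambda$ and every $k$-algebra $R$,
$$
Y_\lambda(R)=\bigl\{L\in\Gr(R)\bigm| \ext^jL\subseteq u^{-(\lambda_1+\cdots+\lambda_j)}\ext^jL_0\text{ for }1\leq j\leq m\bigr\}.
$$
\end{theorem}

For $\lambda=(1^s)$, the variety $Y_\lambda$ contains the variety of square-zero symmetric matrices of rank at most $s$ as an open subset. This is the case studied in \cite{Luo26}. Over general CM fields every $\lambda$ occurs.

\subsection{Proof idea}
Let $X_\lambda$ be the scheme defined by the conditions in Theorem \ref{thm:intro-equations}. Pappas and Rapoport \cite{PR08} proved that the ind-scheme $\Gr$ is reduced. Hence $X_\lambda$ lies in some large reduced union of Schubert varieties, and we shrink this union step by step. If $\ext^jL$ has a pole of order $a$ on a Schubert variety $Y$, then the locus where the order is at most $a-1$ is the zero scheme of the leading coefficient
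$$
\varphi:\ext^j(L/uL)\lr\ext^j(L_0/uL_0).
$$
We must show that this zero scheme is reduced.

The steps can be ordered so that $\varphi$ always has rank at most one. Its image and coimage then define two isotropic $j$-planes over an open subset of $Y$. The closure of their graph is a collapsing
$$
\xymatrix{
\wt Y\ar@{^(->}[r]\ar[dr]_-{\pi}&\IGr(j,L_0/uL_0)\times\IGr(j,L/uL)\ar[d]\\
&Y
}
$$
on which $\varphi$ becomes a section $f$ of a line bundle. Frobenius splitting shows that the ideal of $\varphi$ is the direct image of the ideal of $f$. It remains to see that the divisor of $f$ is reduced. Its multiplicities are pairings of a weight with coroots, and some of these pairings equal $2$. We show that the corresponding reflections lower the length by more than one, so that they give no divisor. Here we use the position of the self-dual vertex among the walls.

\begin{remark}
\begin{enumerate}
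\item We prove nothing for $p=2$, or for polarizations of degree divisible by $p$. At other parahoric levels the wedge condition is known to be insufficient in general, see \cite{PR09,Smi15,Luo24}.
\item Condition \eqref{equ:intro-wedge} is modeled on Tanisaki's equations for nilpotent orbit closures \cite{Tan82,Wey89}. The use of Frobenius splitting for local models goes back to G\"ortz \cite{Gor01}. A Kempf collapsing is also the starting point of \cite{Luo26}, where it is combined with a Koszul complex and good filtrations. We use neither, and this is why no bound on $p$ appears. The length estimate in \S\ref{sec:multiplicity} is analogous to the description of the roots occurring in the quantum Bruhat graph \cite{BFP99}, which is used for topological questions in \cite{LRVW26}.
\end{enumerate}
\end{remark}

\section{Twisted affine Grassmannians}
Throughout, $k$ is an algebraically closed field of characteristic $p>2$. In \S\S2--4 we assume $n\geq 2$. For $n=1$ the ind-schemes considered there are reduced points.

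\subsection{Self-dual lattices}
Put $m=\lfloor n/2\rfloor$ and $i'=n+1-i$. We equip $k(\!(u)\!)^n$, with basis $e_1,\dots,e_n$, with the hermitian form
$$
h(v,w)=\sum_i v_i\,\overline{w_{i'}},\qquad \bar u=-u.
$$
A vector $y\in\mathbb R^m$ is extended to $n$ coordinates by the rule $y_{i'}=-y_i$. For $y\in\ZZ^m$ we have the self-dual lattice
$$
L_y=\bigoplus_{i=1}^n u^{-y_i}k[\![u]\!]e_i .
$$
We write $\epsilon_1,\dots,\epsilon_m$ for the standard basis of $\ZZ^m$.

Let $G=\SU(h)$, a group over $k(\!(u^2)\!)$, and let $LG$ be its loop group. Let $K$ and $H$ be the positive loop groups of $\UU(L_0)$ and $\SU(L_0)$. The form $h$ induces a nondegenerate symmetric form on $\bF=L_0/uL_0$, and $H$ is a parahoric subgroup of $LG$ with reductive quotient $\SO(\bF)$. Let $I\subseteq H$ be the Iwahori subgroup of matrices that are upper triangular modulo $u$. Put
$$
\Gr=LG/H,\qquad \Fl=LG/I.
$$
Then $\Gr(R)$ is the set of self-dual $R[\![u]\!]$-lattices $L\subset R(\!(u)\!)^n$ with $\ext^nL=\ext^nL_0$, see \cite[\S4]{PR08}. Indeed, such a lattice is \'etale locally isometric to $L_0$, and the isometry can be adjusted to have determinant one. The quotients $L/uL$ form a vector bundle $\cE$ on $\Gr$ with a nondegenerate symmetric form.

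A \emph{partition} will mean a sequence of integers $\mu=(\mu_1\geq\cdots\geq\mu_m\geq0)$. We put
$$
|\mu|_j=\mu_1+\cdots+\mu_j,
$$
and write $\mu\leq\lambda$ if $|\mu|_j\leq|\lambda|_j$ for $1\leq j\leq m$. The total sizes need not agree. We say that $j$ is a \emph{corner} of $\mu$ if $j<m$ and $\mu_j>\mu_{j+1}$, or if $j=m$ and $\mu_m>0$.

By the Cartan decomposition, the $K$-orbits on $\Gr$ are the $\Gr_\mu=K\cdot L_\mu$, where $\mu$ is a partition. Counting affine roots gives
\begin{equation}\label{equ:dim}
\dim\Gr_\mu=\sum_{i=1}^m(n+1-2i)\mu_i .
\end{equation}
Put $\Gr_\mu^+=H\cdot L_\mu$. We have $\Gr_\mu=\Gr_\mu^+$ unless $n=2m$ and $\mu_m>0$. In that case $\Gr_\mu$ contains a second $H$-orbit $\Gr_\mu^-$, obtained by exchanging $e_m$ and $e_{m'}$. Let $Y_\mu$ and $Y_\mu^\pm$ be the reduced closures of $\Gr_\mu$ and $\Gr_\mu^\pm$.

\subsection{Schubert varieties}
A \emph{Schubert variety} is the reduced closure of an $I$-orbit in a partial affine flag variety of $G$. For example, $Y_\mu^+$ is one. For a word $\bs=(s_1,\dots,s_l)$ in the simple affine reflections, let
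$$
D(\bs)=P_{s_1}\times^I\cdots\times^IP_{s_l}/I
$$
be the Demazure variety. Every subword $\bs'$ gives a closed subvariety $D(\bs')\subseteq D(\bs)$. We use the following known results. They apply to $G$ and to $\SL_n$, both of which are simply connected and tamely ramified.

\begin{theorem}\label{thm:known}
\begin{enumerate}
\item The partial affine flag varieties are reduced ind-schemes. Thus every closed subscheme of finite type is contained in a reduced one.
\item Schubert varieties are normal and Cohen--Macaulay.
\item For any word $\bs$, the variety $D(\bs)$ has a Frobenius splitting that is compatible with all $D(\bs')$.
\item The scheme-theoretic intersection of two reduced finite unions of Schubert varieties is reduced.
\end{enumerate}
\end{theorem}
\begin{proof}
Parts (1) and (2) are \cite[Theorems 0.2 and 0.3]{PR08}, see also \cite[Theorem 4.1]{FHLR}. Part (3) is due to Mathieu \cite[Ch.~VIII]{Mat88}; for twisted loop groups see \cite[Proposition 9.6]{PR08} and its proof. That proposition is stated for reduced words. Its proof is the Mehta--Ramanathan criterion applied to the boundary divisors of $D(\bs)$, and does not use this assumption; compare \cite[Theorem 2.2.3]{BK05} and \cite[\S5.4]{Cas22}. By (2) and (3), a Schubert variety is split compatibly with all its Schubert subvarieties. This gives (4), by \cite[Proposition 1.2.1]{BK05}.
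\end{proof}

We also need a standard fact about the isotropic Grassmannian $\IGr(j,\bF)$, where $1\leq j\leq m$. It is connected if $2j<n$, and has two components if $2j=n$. In the second case
\begin{equation}\label{equ:pm}
\ext^m\bF=\ext^m_+\bF\oplus\ext^m_-\bF,
\end{equation}
where the two summands are spanned by the lines $\det R$ for $R$ in the two components. We let the sign $+$ correspond to $\langle e_1,\dots,e_m\rangle$.

\begin{lemma}\label{lem:plucker}
Let $\Omega$ be a component of $\IGr(j,\bF)$, with tautological bundle $\cR$. Then $\ext^j\bF^\vee\to H^0(\Omega,\det\cR^\vee)$ is surjective.
\end{lemma}
\begin{proof}
The modules $\ext^j\bF$ for $2j<n$, and the two summands in \eqref{equ:pm}, are irreducible under $\SO(\bF)$. To see this, take an orthonormal basis. The diagonal sign matrices split each of these modules into lines with distinct characters, and the signed permutation matrices permute the lines transitively. Hence the map is injective on the appropriate irreducible module. It is then bijective on this module, since the two dimensions agree in characteristic zero, and do not depend on $p$ by Kempf vanishing.
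\end{proof}

\subsection{The leading coefficient}
For $1\leq j\leq m$ and $a\geq0$, let $Z(j,a)\subset\Gr$ be the closed subfunctor defined by
$$
\ext^jL\subseteq u^{-a}\ext^jL_0 .
$$
On $Z(j,a)$, multiplication by $u^a$ induces a map $\ext^j\cE\to\ext^j\bF\otimes\cO$. Using the form on $\cE$, we view it as a section
$$
\varphi\in\Gamma\bigl(Z(j,a),\ \ext^j\bF\otimes\ext^j\cE\bigr).
$$
For $a\geq1$, the zero scheme of $\varphi$ is $Z(j,a-1)$.

Suppose that $|\nu|_j=a$ and that $j$ is a corner of $\nu$. Then
\begin{equation}\label{equ:leading}
\varphi(L_\nu)=\pm(e_1\wedge\cdots\wedge e_j)\otimes(u^{\nu_1}e_{1'}\wedge\cdots\wedge u^{\nu_j}e_{j'}).
\end{equation}
By equivariance, for every $L\in\Gr_\nu$ the tensor $\varphi(L)$ spans $\det R(L)\otimes\det R'(L)$, for unique isotropic $j$-planes
$$
R(L)\subset\bF,\qquad R'(L)\subset L/uL.
$$
When $2j=n$, we write $\varphi=\varphi_++\varphi_-$ according to \eqref{equ:pm}. The two orbits $\Gr_\nu^\pm$ are distinguished by the component containing $R(L)$. Hence
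\begin{equation}\label{equ:vanish}
\varphi_-=0\text{ on }Y_\nu^+,\qquad \varphi_+=0\text{ on }Y_\nu^- .
\end{equation}

\subsection{Closure relations}
For a partition $\lambda$, define the projective scheme
$$
X_\lambda=\bigcap_{j=1}^m Z(j,|\lambda|_j)\subset\Gr .
$$

\begin{lemma}\label{lem:closure}
\begin{enumerate}
\item We have $(X_\lambda)_{\mathrm{red}}=Y_\lambda=\bigcup_{\mu\leq\lambda}\Gr_\mu$.
\item If $n=2m$ and $\lambda_m>0$, then $Y_\lambda^+\cap Y_\lambda^-=Y_{\lambda-\epsilon_m}$ as schemes.
\end{enumerate}
\end{lemma}
\begin{proof}
Clearly $L_\mu\in X_\lambda$ if and only if $\mu\leq\lambda$. The order on partitions is generated by the moves $\lambda\mapsto\lambda-\epsilon_a+\epsilon_b$ with $a<b$, and $\lambda\mapsto\lambda-\epsilon_a$. A move of the first kind is a closure relation already in the affine Grassmannian of the Levi subgroup $\GL_m(k(\!(u)\!))$ of the unitary group.

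For a move of the second kind, let $y$ be obtained from $\lambda$ by replacing $\lambda_a$ by $\lambda_a-1$ or by $-(\lambda_a-1)$. In both cases $l=\lambda_a+y_a$ is odd. Hence the transvection $g_t:e_{a'}\mapsto e_{a'}+tu^{-l}e_a$ is unitary for $t\in k$. In the plane $\langle e_a,e_{a'}\rangle$, the lattice $g_tL_y$ has the basis
$$
u^{y_a}e_{a'}+tu^{-\lambda_a}e_a,\qquad u^{-y_a}e_a.
$$
For $t\neq0$ it lies in $\Gr_\lambda$. Setting $t=0$ gives $L_y\in Y_\lambda$, which proves (1).

In the situation of (2), take $a=j=m$. For $t\neq0$ we have $R(g_tL_y)=\langle e_1,\dots,e_m\rangle$, so $L_y\in Y_\lambda^+$ for both choices of $y$. Thus $Y_{\lambda-\epsilon_m}\subseteq Y_\lambda^+$, and by symmetry $Y_{\lambda-\epsilon_m}\subseteq Y_\lambda^-$. Conversely, if $\Gr_\mu$ meets $Y_\lambda^+\cap Y_\lambda^-$, then $\mu\leq\lambda$, and $|\mu|_m<|\lambda|_m$ by \eqref{equ:vanish}. Hence $\mu\leq\lambda-\epsilon_m$. The intersection is reduced by Theorem \ref{thm:known}(4).
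\end{proof}

\section{Equations of twisted Schubert varieties}

\subsection{Lowering the order of a pole}
The next section is devoted to the following statement.

\begin{theorem}\label{thm:key}
Let $j$ be a corner of the partition $\nu$, and let $a=|\nu|_j$. Then the coefficients of $\varphi$ generate a radical ideal in $\cO_{Y_\nu^+}$. In other words, $Y_\nu^+\cap Z(j,a-1)$ is reduced.
\end{theorem}

We will apply it to certain unions.

\begin{corollary}\label{cor:union}
Keep this notation. Let $Y'\subset Z(j,a-1)$ be a reduced finite union of Schubert varieties, and let $Y''=Y'\cup Y_\nu^+$, with its reduced structure. Then $Y''\cap Z(j,a-1)$ is reduced. If $j=m$, the same holds for $Y''=Y'\cup Y_\nu$.
\end{corollary}
\begin{proof}
We work on an affine open subset of $Y''$ on which $\cE$ is free. Let $\varphi_i$ be the coefficients of $\varphi$, and let $\psi$ be a function vanishing at their common zeros. By Theorem \ref{thm:key}, there are functions $c_i$ such that $\psi-\sum c_i\varphi_i$ vanishes on $Y_\nu^+$. It also vanishes on $Y'$, where both $\psi$ and $\varphi$ are zero. Hence $\psi=\sum c_i\varphi_i$.

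The last assertion is new only if $2j=n$. By Theorem \ref{thm:key} and \eqref{equ:vanish}, the function $\psi$ agrees on $Y_\nu^+$ with a combination $\psi_+$ of the coefficients of $\varphi_+$. By symmetry it agrees on $Y_\nu^-$ with a combination $\psi_-$ of the coefficients of $\varphi_-$. Since $\psi_\pm$ vanishes on $Y_\nu^\mp\cup Y'$, we get $\psi=\psi_++\psi_-$.
\end{proof}

\subsection{The main theorem}

\begin{theorem}\label{thm:equations}
For every partition $\lambda$ we have $X_\lambda=Y_\lambda$. This scheme is Cohen--Macaulay.
\end{theorem}
\begin{proof}
By Theorem \ref{thm:known}(1), the scheme $X_\lambda$ is a closed subscheme of a reduced finite union $Y$ of varieties $Y_\mu$. Choose $Y$ minimal with this property. Put
$$
d_j(\mu)=|\mu|_j-|\lambda|_j,\qquad
\delta=\max\{d_j(\mu)\mid \Gr_\mu\subseteq Y,\ 1\leq j\leq m\},
$$
and $d_0(\mu)=0$. If $\delta\leq0$, then $Y\subseteq Y_\lambda\subseteq X_\lambda\subseteq Y$, as desired. Suppose that $\delta>0$. We choose an index $j$ at which $\delta$ is attained, and an integer $c\geq0$, as follows.
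\begin{itemize}
\item[(a)] If $\lambda_m>0$ and $\delta$ is attained at the index $m$, let $j=m$ and $c=0$.
\item[(b)] Otherwise, let $j$ be the least index at which $\delta$ is attained, and let $c=\lambda_j$.
\end{itemize}
Put $a=|\lambda|_j+\delta$, so that $Y\subset Z(j,a)$. Call $\mu$ \emph{extremal} if $\Gr_\mu\subseteq Y$ and $|\mu|_j=a$. Every extremal $\mu$ satisfies
\begin{equation}\label{equ:gap}
\mu_j\geq c+1,\qquad\text{and}\qquad \mu_{j+1}\leq c\ \text{ if }j<m.
\end{equation}
Indeed, in case (a) the inequality $d_{m-1}(\mu)\leq d_m(\mu)$ gives $\mu_m\geq\lambda_m\geq1$. In case (b) the inequality $d_{j-1}(\mu)<d_j(\mu)$ gives $\mu_j>\lambda_j$, and $d_{j+1}(\mu)\leq d_j(\mu)$ gives $\mu_{j+1}\leq\lambda_{j+1}\leq\lambda_j$.

Now consider
$$
\nu=\bigl(a-(j-1)(c+1),\ \underbrace{c+1,\dots,c+1}_{j-1},\ \underbrace{c,\dots,c}_{m-j}\bigr).
$$
Since an extremal $\mu$ exists, \eqref{equ:gap} gives $a\geq j(c+1)$. So $\nu$ is a partition with corner $j$ and $|\nu|_j=a$. Again by \eqref{equ:gap}, every extremal $\mu$ satisfies $\mu\leq\nu$.

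We claim that $\Gr_\mu\subseteq Y_\nu^+$ for every extremal $\mu$ if $j<m$. This is clear unless $n=2m$ and $c>0$. In that case, by Lemma \ref{lem:closure}(2), it suffices to show that $|\mu|_m<|\nu|_m$. If equality holds, then $\mu_i=c$ for all $i>j$. Since $\lambda_i\leq c$ for $i>j$ and $d_m(\mu)\leq d_j(\mu)$, this forces $\lambda_m=c>0$ and $d_m(\mu)=\delta$. We would then be in case (a), where $j=m$. This proves the claim.

Let $Y'\subset Y$ be the reduced union of the orbits that are not extremal. Put $Y''=Y'\cup Y_\nu^+$ if $j<m$, and $Y''=Y'\cup Y_\nu$ if $j=m$. We have shown that $Y\subseteq Y''$. By Corollary \ref{cor:union}, the $H$-stable scheme $Y''\cap Z(j,a-1)$ is a reduced union of Schubert varieties. By Theorem \ref{thm:known}(4),
$$
Y\cap Z(j,a-1)=Y\cap\bigl(Y''\cap Z(j,a-1)\bigr)
$$
is reduced, and so equals $Y'$. It contains $X_\lambda$, because $a-1\geq|\lambda|_j$. This contradicts the minimality of $Y$. Hence $X_\lambda=Y_\lambda$.

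If $Y_\lambda$ is irreducible, it is Cohen--Macaulay by Theorem \ref{thm:known}(2). Otherwise Lemma \ref{lem:closure}(2) gives an exact sequence
$$
0\lr\cO_{Y_\lambda}\lr\cO_{Y_\lambda^+}\oplus\cO_{Y_\lambda^-}\lr\cO_{Y_{\lambda-\epsilon_m}}\lr0 .
$$
By \eqref{equ:dim}, the variety $Y_{\lambda-\epsilon_m}$ has pure codimension one in $Y_\lambda$. The depth lemma and induction on $\lambda_m$ finish the proof.
\end{proof}

\begin{remark}
The scheme $X_\lambda$ is defined over $\ZZ[1/2]$, and geometric reducedness of fibers is a constructible property. Hence $X_\lambda$ is reduced in characteristic zero as well.
\end{remark}

\section{The ideal of the leading coefficient}
We now prove Theorem \ref{thm:key}. We fix $\nu$ and a corner $j$, and put
$$
Y=Y_\nu^+,\qquad \omega=\epsilon_1+\cdots+\epsilon_j,\qquad R_0=\langle e_1,\dots,e_j\rangle\subset\bF.
$$

\subsection{The collapsing}
Let $\Omega$ be the component of $\IGr(j,\bF)$ containing $R_0$. Then $\Omega=H/P$, where the stabilizer $P$ of $R_0$ is a parahoric subgroup containing $I$. Let $\cG$ be the component of the relative isotropic Grassmannian
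$$
\IGr(j,\cE)=LG\times^H\IGr(j,\bF)
$$
containing $(L_\nu,R'(L_\nu))$. It is a partial affine flag variety of $G$, and there is a smooth projection $\Fl\to\cG$ over $\Gr$. Let $\cG_Y$ be the inverse image of $Y$ in $\cG$. We write $\cR$ and $\cR'$ for the tautological bundles on $\Omega$ and $\cG$, and put
$$
\cL=\det\cR^\vee\otimes\det\cR'^\vee .
$$
This line bundle on $\Omega\times\cG_Y$ is ample relative to the projection $\pi:\Omega\times\cG_Y\to Y$.

Let $\wt Y\subseteq\Omega\times\cG_Y$ be the reduced closure of
$$
\bigl\{(R(L),L,R'(L))\bigm| L\in\Gr_\nu^+\bigr\}.
$$
It maps onto $Y$. On a dense subset of $\wt Y$, hence on all of $\wt Y$, the section $\pi^*\varphi$ lies in the line subbundle $\det\cR\otimes\det\cR'$ of $\ext^j\bF\otimes\ext^j\cE$. It therefore defines a nonzero section
$$
f\in\Gamma(\wt Y,\cL^{-1}).
$$

\subsection{Multiplicity one}\label{sec:multiplicity}
We identify the standard apartment of $G$ with $\mathbb R^m$. The stabilizer of a point $x$ consists of the matrices $(g_{ab})$ with $\operatorname{ord}_u g_{ab}\geq x_b-x_a$. In particular, the point $y\in\ZZ^m$ has the same stabilizer as $L_y$.

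Let $T\subset\SO(\bF)\subset H$ be the diagonal torus. The affine root vectors are the nonzero elements
$$
u^lE_{ab}-(-u)^lE_{b'a'},\qquad a\neq b,\quad l\in\ZZ.
$$
For $b=a'$, this element is nonzero only when $l$ is odd. Hence the walls, the $T$-weights $\alpha$ of their root groups, and the coroots are as follows, with $1\leq a,b\leq m$.
$$
\begin{array}{l|c|c}
\text{wall}&\pm\alpha&\pm\alpha^\vee\\ \hline
x_a-x_b=l,\quad l\in\ZZ&\epsilon_a-\epsilon_b&\epsilon_a-\epsilon_b\\
x_a+x_b=l,\quad l\in\ZZ&\epsilon_a+\epsilon_b&\epsilon_a+\epsilon_b\\
x_a=l,\quad l\in\frac12+\ZZ&2\epsilon_a&\epsilon_a\\
x_a=l,\quad l\in\ZZ\quad(n\text{ odd only})&\epsilon_a&2\epsilon_a
\end{array}
$$
In the first two rows $a\neq b$. For each wall, the two opposite root groups generate the image of a homomorphism $\SL_2\to LG$, whose restriction to the diagonal torus is $\alpha^\vee$.

By a \emph{wall function} we mean one of the affine functions $\pm(x_a\pm x_b-l)$ or $\pm(x_a-l)$ whose zero set is a wall. The affine Weyl group permutes them. For alcoves $C$ and $C'$, let $\Delta(C,C')$ be the set of wall functions that are negative on $C$ and positive on $C'$. If $C$ is the alcove of $I$, then $\#\Delta(C,C')$ is the dimension of the orbit $I\cdot C'\subset\Fl$.

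\begin{lemma}\label{lem:length}
Let $\Delta=\Delta(C,C')$, let $\beta\in\Delta$, and let $\sigma$ be the reflection in the wall $\beta=0$. Suppose that there is $\gamma\in\Delta$ with $\gamma\neq\beta$ and $-\gamma\circ\sigma\in\Delta$. Then $\#\Delta(C,\sigma C')\leq\#\Delta-2$.
\end{lemma}
\begin{proof}
Fix $z\in C$ and $z'\in C'$, and let $\xi\in\Delta(C,\sigma C')$. If $\xi(z')>0$, then $\xi\in\Delta$, and we put $\xi^*=\xi$. Otherwise we put $\xi^*=\xi\circ\sigma=\xi-c\beta$, with $c\in\mathbb R$. In this case $\xi^*(z')>0>\xi(z')$, so $c<0$. Hence $\xi^*(z)<\xi(z)<0$, and again $\xi^*\in\Delta$.

In the first case $\xi^*(\sigma z')>0$. In the second case $\xi^*(\sigma z')<0$ and $\xi^*(\sigma z)<0$. So $\xi\mapsto\xi^*$ is injective, and its image contains no function that is negative at $\sigma z'$ and positive at $\sigma z$. Both $\beta$ and $\gamma$ are such functions.
\end{proof}

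\begin{proposition}\label{prop:reduced-divisor}
The zero scheme of $f$ in $\wt Y$ is reduced.
\end{proposition}
\begin{proof}
The set
$$
S^\circ=\{(L,R'(L))\mid L\in\Gr_\nu^+,\ R(L)=R_0\}\subset\cG
$$
is a $P$-orbit. Its closure $S$ is therefore a Schubert variety, and $\wt Y=H\times^PS$ is a locally trivial bundle over $\Omega$ with fiber $S$. Since $f$ is $H$-invariant, it suffices to treat its restriction to $S$, which is a section of $\det\cR'$. We may further pull back to the inverse image $\widehat S\subset\Fl$ of $S$.

Let $C$ be the alcove of $I$. The normal variety $\widehat S$ is the closure of $I\cdot C'$ for an alcove $C'$ of the standard apartment. The orbit $I\cdot C'$ maps into $S^\circ$, so $f$ has no zero on it. We must show that $f$ vanishes to order at most one along each boundary divisor of $\widehat S$.

\emph{Step 1: the position of $C'$.} The image of $C'$ in $S^\circ$ is $(L_y,R'(L_y))$, where $y$ is a signed permutation of $\nu$ with $R(L_y)=R_0$. As in \eqref{equ:leading}, this means that $y_1,\dots,y_j$ are the $j$ largest of the $n$ coordinates of $y$. In particular they are positive, and
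$$
R'(L_y)=\langle u^{y_1}e_{1'},\dots,u^{y_j}e_{j'}\rangle .
$$
Thus $T$ acts on the fiber of $\det\cR'$ at $C'$ through $-\omega$. The pairs $(L_0,R_0)$ and $(L_y,R'(L_y))$ have the same stabilizers as the points $\frac14\omega$ and $y-\frac14\omega$. These points therefore lie in the closures of $C$ and $C'$. So we can choose $z\in C$ and $z'\in C'$ with
\begin{equation}\label{equ:position}
0<z_a<\tfrac12,\qquad y_a-\tfrac12<z_a'<y_a\qquad\text{for }1\leq a\leq j.
\end{equation}
In particular, the set $\Delta=\Delta(C,C')$ contains
\begin{equation}\label{equ:half}
x_a-l\qquad\text{for } 1\leq a\leq j,\quad l\in\{\tfrac12,\tfrac32,\dots,y_a-\tfrac12\}.
\end{equation}

\emph{Step 2: the Chevalley formula.} A boundary divisor of $\widehat S$ is the closure of $I\cdot\sigma C'$, where $\sigma$ is the reflection in the wall of some $\beta\in\Delta$, and
\begin{equation}\label{equ:cover}
\#\Delta(C,\sigma C')=\#\Delta-1.
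\end{equation}
Consider the group $\SL_2$ attached to this wall, with coroot $\alpha^\vee$. Its orbit through $C'$ is the image of a map $\mathbb P^1\to\Fl$. One of its two root groups lies in $I$ and does not fix $C'$. Hence one point of $\mathbb P^1$ maps to $\sigma C'$, and all the others map into $I\cdot C'$. The pullback of $\det\cR'$ to $\mathbb P^1$ is $\SL_2$-equivariant, and so has degree $\pm\langle\omega,\alpha^\vee\rangle$. It follows that the pullback of $f$ vanishes to order $|\langle\omega,\alpha^\vee\rangle|$ at the point over $\sigma C'$.

Since $\widehat S$ is normal, it is smooth along the orbit $I\cdot\sigma C'$, which has codimension one. Hence the order of $f$ along the divisor is at most $|\langle\omega,\alpha^\vee\rangle|$.

\emph{Step 3: the pairing $2$ does not occur.} By the table and \eqref{equ:position}, we have $|\langle\omega,\alpha^\vee\rangle|\leq1$ except in the following two cases.

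The first case is $\beta=x_a+x_b-l$, where $a<b\leq j$ and $l$ is an integer with $1\leq l\leq y_a+y_b-1$. We can write $l=l_a+l_b$ so that $x_a-l_a$ and $x_b-l_b$ both occur in \eqref{equ:half}. Then
$$
-(x_a-l_a)\circ\sigma=-(l-x_b-l_a)=x_b-l_b .
$$
The second case is $\beta=x_a-l$, where $n$ is odd, $a\leq j$, and $l$ is an integer with $1\leq l\leq y_a-1$. The functions $x_a-l\pm\frac12$ both occur in \eqref{equ:half}, and
$$
-(x_a-l+\tfrac12)\circ\sigma=x_a-l-\tfrac12 .
$$
In both cases Lemma \ref{lem:length} contradicts \eqref{equ:cover}.

Thus the divisor of $f$ on $\widehat S$ has no multiple component. An effective Cartier divisor on a normal variety has no embedded points, so it is reduced.
\end{proof}

\subsection{Surjectivity of the direct image}

\begin{proposition}\label{prop:surjective}
The natural map
$$
\ext^j\bF^\vee\otimes\ext^j\cE^\vee\lr\pi_*\bigl(\cL|_{\wt Y}\bigr)
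$$
of coherent sheaves on $Y$ is surjective.
\end{proposition}
\begin{proof}
The quadratic bundle $\cE$ is \'etale locally trivial. By Lemma \ref{lem:plucker} and the K\"unneth formula, the map $\ext^j\bF^\vee\otimes\ext^j\cE^\vee\to\pi_*\cL$ is surjective. It remains to treat $\pi_*\cL\to\pi_*(\cL|_{\wt Y})$.

We first show that $\Omega\times\cG_Y$ is Frobenius split compatibly with $\wt Y$. Let $S_1=H/I$, and let $S_2\subset\Fl$ be the inverse image of $Y$. These are Schubert varieties, and $S_2$ is $H$-stable and contains $\widehat S$. Choose reduced words $\bs_1$ and $\bs_2$ for $S_1$ and $S_2$, and a subword $\bs_2'$ of $\bs_2$ which is a reduced word for $\widehat S$. Consider the composition
$$
\theta:D(\bs_1\bs_2)\lr H\times^IS_2\simeq S_1\times S_2\lr\Omega\times\cG_Y ,
$$
where the isomorphism is $(g,x)\mapsto(gI,gx)$. The first arrow is proper and birational onto a normal variety. The last arrow is a bundle whose fibers are flag varieties. Hence $\theta_*\cO=\cO$. The image of $D(\bs_1\bs_2')$ under $\theta$ is the image of $H\times^I\widehat S$, which is $\wt Y$. So the splitting of Theorem \ref{thm:known}(3) descends to the required one, by \cite[Lemma 1.1.8]{BK05}.

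Let $\mathcal N$ be an ample line bundle on $Y$. For $N\gg0$, the bundle $\cL\otimes\pi^*\mathcal N^N$ is ample. By \cite[Theorem 1.2.8]{BK05}, its sections on the compatibly split subvariety $\wt Y$ extend to $\Omega\times\cG_Y$. Since this holds for all large $N$, the map $\pi_*\cL\to\pi_*(\cL|_{\wt Y})$ is surjective.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:key}]
Let $U\subseteq Y$ be an affine open subset, and let $\psi\in\cO(U)$ vanish at the zeros of $\varphi$. Then $\pi^*\psi$ vanishes at the zeros of $f$. By Proposition \ref{prop:reduced-divisor}, we have $\pi^*\psi=f\cdot\xi$ for a section $\xi$ of $\cL$ on $\wt Y\cap\pi^{-1}(U)$. By Proposition \ref{prop:surjective}, the section $\xi$ comes from a section $\wt\xi$ of $\ext^j\bF^\vee\otimes\ext^j\cE^\vee$ on $U$. The functions $\psi$ and $\wt\xi(\varphi)$ have the same pullback to $\wt Y$. As $\wt Y\to Y$ is surjective and $Y$ is reduced, we conclude that $\psi=\wt\xi(\varphi)$.
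\end{proof}

\subsection{The linear case}
At primes that are unramified in the CM extension we need the corresponding statement for $\GL_n$. For $\SL_n$ in characteristic zero it is the theorem of \cite{KMWY18}. We need it in characteristic $p$, where it follows from the argument above.

For $\lambda=(\lambda_1\geq\cdots\geq\lambda_n)\in\ZZ^n$, let $X_\lambda^{\mathrm{lin}}$ be the scheme of all lattices $L$ such that $\ext^jL\subseteq u^{-|\lambda|_j}\ext^jL_0$ for $1\leq j\leq n$, with equality for $j=n$.

\begin{proposition}\label{prop:linear}
The scheme $X_\lambda^{\mathrm{lin}}$ is the reduced closure of the $L^+\GL_n$-orbit of $\bigoplus_i u^{-\lambda_i}k[\![u]\!]e_i$. It is Cohen--Macaulay.
\end{proposition}
\begin{proof}
The lattices with $\ext^nL=u^{-|\lambda|_n}\ext^nL_0$ form a partial affine flag variety of $\SL_n$. The orbits of $H=L^+\SL_n$ on it are indexed by the dominant $\mu\in\ZZ^n$ with $|\mu|_n=|\lambda|_n$, and their closure order is the dominance order.

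Suppose that $j<n$ and $\nu_j>\nu_{j+1}$. Then the leading coefficient on the orbit of $\nu$ determines $j$-planes in $\bF$ and in $\cE^\vee$. We form $\wt Y$ with the ordinary Grassmannians of $\bF$ and $\cE^\vee$. Every coroot of $\SL_n$ satisfies $|\langle\omega,\alpha^\vee\rangle|\leq1$, so Step 2 suffices to prove Proposition \ref{prop:reduced-divisor}. The proofs of Proposition \ref{prop:surjective}, Theorem \ref{thm:key} and the first part of Corollary \ref{cor:union} are unchanged.

In the proof of Theorem \ref{thm:equations}, we let $j$ range over $1,\dots,n-1$, note that $d_n(\mu)=0$, and always use rule (b). We take
$$
\nu=\bigl(a-(j-1)(c+1),\ \underbrace{c+1,\dots,c+1}_{j-1},\ \underbrace{c,\dots,c}_{n-j-1},\ b\bigr),
$$
with $b$ determined by $|\nu|_n=|\lambda|_n$. By \eqref{equ:gap} we have $b\leq c$, and every extremal $\mu$ satisfies $\mu\leq\nu$. All orbit closures are irreducible, and the proof concludes as before.
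\end{proof}

\section{Applications to unitary Shimura varieties}

\subsection{The wedge local model}
Let $W$ be a complete discrete valuation ring with residue field $k$ and uniformizer $\varpi$. Let $B$ be a finite free commutative $W$-algebra with a $W$-linear involution, and let $\Sigma$ be the set of $W$-algebra maps $B\to W$. We assume:
\begin{itemize}
\item $B[1/\varpi]=\prod_{\tau\in\Sigma}W[1/\varpi]$, and the involution acts on $\Sigma$ without fixed points;
\item $B\otimes k$ is a product of rings of the form $k[u]/(u^e)$.
\end{itemize}
These assumptions hold for $B=O_F\otimes_\ZZ W$, where $F$ is a CM field and $W$ is of mixed characteristic and large enough. They also hold for $B=O_F\otimes_{O_{F_0}}O_{\breve F}$, where $F/F_0$ is a ramified quadratic extension of $p$-adic fields.

Fix integers $r_\tau\geq0$ for $\tau\in\Sigma$, with $r_\tau+r_{\bar\tau}=n$, and put $g=\sum r_\tau$. Choose a basis $a_1=1,a_2,\dots$ of $B$, and put
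$$
\ba=\sum_lt_la_l,\qquad Q_i=\prod_{\tau\in\Sigma}\tau(\ba)^{\max(r_\tau-i,\,0)}\in W[t_1,t_2,\dots].
$$
Let $\Lambda=B^n$, with the hermitian form $h(v,w)=\sum v_i\overline{w_{i'}}$. Its unitary group $\UU(\Lambda)$ is smooth over $W$, being the fixed scheme of an involution of a smooth group.

\begin{definition}\label{def:local-model}
The \emph{naive local model} $\MM^\naive$ is the projective $W$-scheme whose $R$-points are the $B\otimes R$-submodules $\cF\subset\Lambda\otimes R$ such that:
\begin{enumerate}
\item the quotient $N=(\Lambda\otimes R)/\cF$ is locally free of rank $g$ over $R$;
\item $h(\cF,\cF)=0$;
\item (Kottwitz condition) $\det(\ba\mid N)=Q_0$.
\end{enumerate}
The \emph{wedge local model} $\MM^\wedge\subseteq\MM^\naive$ is defined by the further condition:
\begin{enumerate}
\item[(4)] (Wedge condition) $\ext^{g-i}(\ba\mid N)\equiv0\bmod Q_i$ for $0\leq i<n$.
\end{enumerate}
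The \emph{local model} $\MM^\loc$ is the scheme-theoretic closure of the generic fiber in $\MM^\naive$.
\end{definition}

Each $Q_i$ is monic in $t_1$. Hence (4) is a closed condition, and its case $i=0$ is equivalent to (3). Neither condition depends on the basis. On the generic fiber, $N$ is the sum of its $\tau$-eigenspaces, which have rank $r_\tau$. So the generic fiber of $\MM^\naive$ is a product of Grassmannians $\Gr(r_\tau,n)$, one for each pair $\{\tau,\bar\tau\}$, and (4) holds on it. Therefore
$$
\MM^\loc\subseteq\MM^\wedge\subseteq\MM^\naive .
$$

We now embed the special fiber into a product of affine Grassmannians. Write $B\otimes k=\prod_xB_x$, where $x$ runs over the $W$-algebra maps $B\to k$ and $B_x=k[u]/(u^{e_x})$. Let $\Sigma_x$ be the set of $\tau$ that reduce to $x$, so that $\#\Sigma_x=e_x$. Put
$$
n_{x,j}=\#\{\tau\in\Sigma_x\mid r_\tau>n-j\},\qquad 1\leq j\leq n.
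$$
Then
\begin{equation}\label{equ:count}
n_{x,1}+\cdots+n_{x,j}=\sum_{\tau\in\Sigma_x}\max\bigl(r_\tau-(n-j),\,0\bigr).
\end{equation}
For a $k$-algebra $R$ and $\cF\in\MM^\naive(R)$, let $M_x\subseteq L_0=R[\![u]\!]^n$ be the inverse image of the $x$-component $\cF_x$. It is a lattice, and $L_0/M_x$ is the $x$-component $N_x$ of $N$.

\begin{lemma}\label{lem:fitting}
We have $\ext^nM_x=u^{n_{x,1}+\cdots+n_{x,n}}\ext^nL_0$. If $\cF\in\MM^\wedge(R)$, then
$$
\ext^jM_x\subseteq u^{n_{x,1}+\cdots+n_{x,j}}\ext^jL_0\qquad\text{for }1\leq j\leq n .
$$
\end{lemma}
\begin{proof}
Let $b\in B\otimes k$ be the element with component $u$ at $x$, and component $1$ elsewhere. Specialize $\ba$ to $t-b$, where $t$ is a variable. The endomorphism $t-b$ of $N[t]$ is a presentation of $N$ as an $R[t]$-module, so its $(g-i)$-minors generate the Fitting ideal $\Fitt_i(N)$. After the base change $R[t]\to R[\![u]\!]$, $t\mapsto u$, the module $N$ becomes $N_x$. By \eqref{equ:count}, the polynomial $Q_{n-j}$ becomes a unit times $u^{n_{x,1}+\cdots+n_{x,j}}$. Finally, $\Fitt_{n-j}(N_x)$ is generated by the $j$-minors of the inclusion $M_x\to L_0$. The two assertions thus follow from conditions (3) and (4).
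\end{proof}

We attach to each orbit $\{x,\bar x\}$ of the involution a lattice $L_x$ and a scheme $X_x$.

Suppose that $x\neq\bar x$. Then $\cF_{\bar x}$ is the orthogonal complement of $\cF_x$. We choose the representative $x$, and put
$$
L_x=M_x,\qquad \lambda_x=(-n_{x,1},\dots,-n_{x,n}),\qquad X_x=X^{\mathrm{lin}}_{\lambda_x}.
$$

Suppose that $x=\bar x$. The involution acts freely on $\Sigma_x$, so $e_x=2d$ is even, and its two eigenspaces on $B_x$ have dimension $d$. We may take the generator $u$ to be an eigenvector, and then necessarily $\bar u=-u$. We put
$$
L_x=u^{-d}M_x,\qquad \lambda_x=(d-n_{x,1},\dots,d-n_{x,m}),\qquad X_x=X_{\lambda_x}.
$$
Here $n_{x,j}+n_{x,j'}=2d$, and $\lambda_x$ is the partition whose columns have lengths $\min(r_\tau,r_{\bar\tau})$, one for each pair $\{\tau,\bar\tau\}\subseteq\Sigma_x$. By (2), the form $h$ is integral on $L_x$. By Lemma \ref{lem:fitting}, we have $\ext^nL_x=\ext^nL_0$. Hence $L_x$ is self-dual, and is a point of $\Gr$.

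The map $\cF\mapsto(L_x)$ is a closed immersion of $\MM^\naive\otimes k$ into the product of these affine Grassmannians.

\begin{proposition}\label{prop:criterion}
Let $\MM$ be a closed subscheme of $\MM^\naive$ that contains $\MM^\loc$. Suppose that $\MM\otimes k\subseteq\prod X_x$. Then $\MM=\MM^\loc$ and $\MM\otimes k=\prod X_x$.
\end{proposition}
\begin{proof}
Let $J_j\subseteq B$ be the intersection of the kernels of those $\tau$ with $r_\tau>n-j$. This ideal is a direct summand of $B$ as a $W$-module. Put $\cF=\bigoplus_jJ_je_j$. For each $\tau$ we have $\tau(J_j)=0$ or $\bar\tau(J_{j'})=0$, so $\cF$ is isotropic. The $\tau$-eigenspace of $(\Lambda/\cF)[1/\varpi]$ has dimension $r_\tau$. Hence $\cF\in\MM^\loc(W)$.

The image of $J_j$ in $B_x$ is an ideal of colength $n_{x,j}$, and so equals $(u^{n_{x,j}})$. Thus the reduction of $\cF$ is the tuple of standard lattices of types $\lambda_x$. The smooth group $\UU(\Lambda)$ preserves $\MM^\loc$, so $\MM^\loc\otimes k$ contains the reduced closure of the orbit of this tuple. By Theorem \ref{thm:equations} and Proposition \ref{prop:linear}, this closure is $\prod X_x$. We obtain
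$$
\prod X_x\subseteq\MM^\loc\otimes k\subseteq\MM\otimes k\subseteq\prod X_x .
$$
Let $\mathcal J$ be the ideal of $\MM^\loc$ in $\MM$. Since $\MM^\loc$ is flat and the special fibers agree, we have $\mathcal J=\varpi\mathcal J$. But $\mathcal J$ is killed by a power of $\varpi$, so $\mathcal J=0$.
\end{proof}

\begin{theorem}\label{thm:local}
We have $\MM^\wedge=\MM^\loc$. This scheme is flat over $W$, normal and Cohen--Macaulay, and its special fiber is the reduced scheme $\prod X_x$.
\end{theorem}
\begin{proof}
By Lemma \ref{lem:fitting}, Proposition \ref{prop:criterion} applies to $\MM^\wedge$. The special fiber is reduced and Cohen--Macaulay by Theorem \ref{thm:equations} and Proposition \ref{prop:linear}. The generic fiber is smooth. Together with flatness, this shows that $\MM^\wedge$ is Cohen--Macaulay and regular in codimension one.
\end{proof}

\subsection{The conditions of Pappas and Kottwitz}
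Let $F/F_0$ be a ramified quadratic extension of $p$-adic fields, with a uniformizer $\pi_F$ such that $\bar\pi_F=-\pi_F$. Let $W=O_{\breve F}$, $B=O_F\otimes_{O_{F_0}}W$ and $\Pi=\pi_F\otimes1$. Every self-dual hermitian $O_F$-lattice of rank $n$ becomes isomorphic to $\Lambda$ over $W$. In signature $(r,s)$, the Kottwitz condition says that $\Pi$ has characteristic polynomial $(t-\pi_F)^r(t+\pi_F)^s$ on $N$. Pappas's model $\MM^{\mathrm P}\subseteq\MM^\naive$ is defined by
$$
\ext^{s+1}(\Pi-\pi_F\mid N)=0,\qquad \ext^{r+1}(\Pi+\pi_F\mid N)=0 .
$$
It is the base change to $W$ of the model in \cite{Pap00,Luo26}.

\begin{corollary}\label{cor:Pappas}
For every odd $p$ and every $(r,s)$, we have $\MM^{\mathrm P}=\MM^\loc$.
\end{corollary}
\begin{proof}
We may assume that $s\leq r$. There is a single point $x$, with $\lambda_x=(1^s)$. The two conditions hold on the generic fiber. By Proposition \ref{prop:criterion}, it suffices to show that $\MM^{\mathrm P}\otimes k\subseteq X_{(1^s)}$. Both schemes are $K$-stable, and every orbit closure contains $L_0$. So we may work in the open neighborhood of $L_0$ where $\cF$ is spanned over $R$ by the columns of $X+u\cdot1_n$, for an $n\times n$ matrix $X$ over $R$.

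Stability under $u$ gives $X^2=0$. Hence $L_x=(1+u^{-1}X)L_0$, and $u$ acts on $N$ by $-X$. Every minor of $1+u^{-1}X$ is a signed sum of terms $u^{-i}\Delta_i$, where $\Delta_i$ is an $i$-minor of $X$. On $\MM^{\mathrm P}\otimes k$ we have $\Delta_i=0$ for $i>s$. Therefore $\ext^jL_x\subseteq u^{-\min(j,s)}\ext^jL_0$, as required.
\end{proof}

We return to a general algebra $B$. When $x\neq\bar x$ for all $x$, the next statement is the conjecture of Pappas and Rapoport \cite{PR03} proved in \cite{MWY21}.

\begin{corollary}\label{cor:Kottwitz}
The scheme $\MM^\naive$ is flat if and only if $|r_\tau-r_{\tau'}|\leq1$ for every $x$ and all $\tau,\tau'\in\Sigma_x$.
\end{corollary}
\begin{proof}
Assume the inequalities. For each $x$ there is then an index $j_0$ such that $n_{x,j}=0$ for $j<j_0$ and $n_{x,j}=e_x$ for $j>j_0$. We claim that the inclusions of Lemma \ref{lem:fitting} hold on all of $\MM^\naive\otimes k$. For $j<j_0$ they follow from $M_x\subseteq L_0$. For $j\geq j_0$ they follow from the formula for $\ext^nM_x$, together with
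$$
\ext^jM_x=\ext^nM_x\otimes\ext^{n-j}M_x^*,\qquad M_x^*\subseteq u^{-e_x}L_0^*,
$$
where $*$ denotes the linear dual. So Proposition \ref{prop:criterion} applies to $\MM^\naive$.

Conversely, suppose that $r_\tau\geq r_{\tau'}+2$ for some $\tau,\tau'\in\Sigma_x$. Replace $r_\tau$ and $r_{\tau'}$ by $r_\tau-1$ and $r_{\tau'}+1$, and adjust the values at the conjugate embeddings to obtain a signature again. This does not change $Q_0$ modulo $\varpi$, and hence does not change $\MM^\naive\otimes k$. It strictly increases the dimension $\frac12\sum_\tau r_\tau r_{\bar\tau}$ of the generic fiber. So the original special fiber has larger dimension than the original generic fiber.
\end{proof}

\subsection{Moduli of abelian schemes}
Let $F$, $\br$ and $E$ be as in the introduction. For a scheme $S$ over $O_E[1/2]$, let $\cA_\br(S)$ be the groupoid of triples $(A,\iota,\kappa)$ such that:
\begin{enumerate}
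\item $A$ is an abelian scheme of dimension $g$ over $S$, with an action $\iota:O_F\to\End(A)$;
\item $\kappa$ is a principal polarization whose Rosati involution induces complex conjugation on $O_F$;
\item $\Lie A$ satisfies the wedge condition \eqref{equ:intro-wedge}.
\end{enumerate}

\begin{theorem}\label{thm:global}
The stack $\cA_\br$ is a Deligne--Mumford stack, flat and of finite type over $O_E[1/2]$. It is normal and Cohen--Macaulay, and its fibers are geometrically reduced.
\end{theorem}
\begin{proof}
The polynomials $Q_i$ have coefficients in $O_E$. So $\cA_\br$ is a closed substack of the usual PEL moduli stack defined by the Kottwitz condition, and it has the same smooth generic fiber. Fix a prime of $E$ of odd residue characteristic. Let $W$ be the ring of integers in a finite extension of the completed maximal unramified extension of $E$ at this prime, large enough to contain all conjugates of $O_F$. Put $B=O_F\otimes W$. It suffices to prove the assertions after base change to $W$.

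The $B$-module $\Hom_W(B,W)$ is free of rank one, and has a generator $\eta$ with $\eta(\bar b)=-\eta(b)$. Indeed, modulo $\varpi$ we can take the coefficient of $u^{e_x-1}$ on each $B_x$ with $x=\bar x$, and a pair of opposite generators on $B_x\times B_{\bar x}$ otherwise. We then lift and antisymmetrize. Composition with $\eta$ identifies perfect hermitian forms with perfect alternating forms for which the adjoint of $b$ is $\bar b$.

The de Rham homology of $A$ is locally free of rank $n$ over $O_F\otimes\cO_S$, and the polarization thus gives it a perfect hermitian form. Since $2$ is invertible, it is \'etale locally isometric to $\Lambda\otimes\cO_S$. Let $\wt\cA$ be the $\UU(\Lambda)$-torsor of such isometries. The Hodge filtration has quotient $\Lie A$, and so defines the right arrow in the local model diagram
$$
\xymatrix{
&\wt\cA\ar[dl]\ar[dr]&\\
\cA_\br\otimes W&&\MM^\wedge .
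}
$$
The left arrow is smooth and surjective. The right arrow is smooth by Serre--Tate and Grothendieck--Messing theory, see \cite[Chapter 3]{RZ96} and \cite[\S2]{Pap00}. The assertions now follow from Theorem \ref{thm:local}.
\end{proof}

\begin{remark}
The same diagram exists over $O_E\otimes\ZZ_{(p)}$ for polarizations of degree prime to $p$, with any level structure away from $p$. Hence \eqref{equ:intro-wedge} gives a flat and normal moduli space for the PEL datum of any hermitian space over a CM field, at every odd prime where the level is the stabilizer of a lattice that is self-dual for the alternating form.
\end{remark}

\end{document}
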